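\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=.35em,topsep=.35em}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Km}{\mathrm{Km}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
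\DeclareMathOperator{\Int}{Int}

\title[Positive scalar curvature on open manifolds]
{Positive Scalar Curvature on Simply Connected Open Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Gromov--Lawson--Stolz classification to open manifolds. In
dimensions at least five, we determine which manifolds that are simply
connected and simply connected at infinity admit a complete metric of
positive scalar curvature, and which admit one of uniformly positive scalar
curvature. The topology and the set of ends may be infinite. The proof uses
a proper bordism theorem, a Kummer construction, and a finiteness theorem
for spin ends. We also show that, in these dimensions, Gromov's question on
products of two open manifolds has a positive answer for all simply
connected factors.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite[Section~4.7]{Gro23} asked whether products of open manifolds
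always carry complete metrics of positive scalar curvature. Chen, Jin and
Jovanovic \cite{CJJ26} showed that three factors suffice, even for a uniform
lower bound, and that two do not. Their construction rests on a criterion of
Das \cite{Das2026}, which is sufficient but not necessary. Their
counterexample is an open handlebody of genus two (see also \cite{YZ26}),
whose fundamental group is free of rank two. This leaves open what happens
when there is no fundamental group.

\begin{problem}\label{prob:main}
\begin{enumerate}
\item Which open manifolds that are simply connected and simply connected at
infinity admit a complete metric with \(\Sc>0\)? Which admit one with
\(\inf\Sc>0\)?
\item Does every product of two simply connected open manifolds admit a
complete metric with \(\Sc>0\)?
\end{enumerate}
\end{problem}

The model for the first question is the classification in the closed case.
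It uses the index homomorphism \(\alpha\colon\Omega^{\Spin}_*\to KO_*\).

\begin{theorem}[\cite{Hit74a,GL1980,Sto92}]\label{thm:GLS}
A closed simply connected manifold \(Y\) of dimension at least five admits a
metric of positive scalar curvature if and only if either \(Y\) is not spin,
or \(Y\) is spin and \(\alpha(Y)=0\).
\end{theorem}

In this paper, we answer both parts of Problem~\ref{prob:main} in dimensions
at least five. A \emph{region} in \(M\) is a codimension-zero submanifold
that is closed as a subset and has compact boundary. An end of \(M\) is
\emph{spin} if it has a spin neighborhood. Let \(\cS(M)\) be the set of spin
ends each of whose neighborhoods contains a spin region \(U\) with
\(\alpha(\partial U)\neq0\). We regard it as a subspace of the space of ends.

\begin{theorem}\label{thm:main}
Let \(M^n\), \(n\geq5\), be an open manifold that is simply connected and
simply connected at infinity.
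\begin{enumerate}
\item \(M\) admits a complete metric with \(\inf\Sc>0\) if and only if
\(\cS(M)\) is empty.
\item If \(M\) is spin, it admits a complete metric with \(\Sc>0\) if and
only if \(\cS(M)\) is empty.
\item If \(M\) is not spin, it admits a complete metric with \(\Sc>0\) if
and only if \(\cS(M)\) is discrete.
\end{enumerate}
\end{theorem}

For instance, a complete metric with \(\Sc>0\) exists whenever \(M\) has one
end, and whenever \(M\) is not spin and has finitely many ends. Part (3) has
no counterpart for closed manifolds. One non-spin summand removes the
obstruction carried by any finite number of ends of the form
\(K3\times[0,\infty)\), but it cannot remove that of infinitely many; see
Example~\ref{ex:K3}.

The second result requires no hypothesis at infinity.

\begin{theorem}\label{thm:two-factors}
Let \(X_1\) and \(X_2\) be simply connected open manifolds with
\(\dim X_1+\dim X_2\geq5\). Then \(X_1\times X_2\) admits a complete metric
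with \(\Sc>0\). It fails to admit one with \(\inf\Sc>0\) if and only if both
factors are spin and there are closed connected hypersurfaces
\(Y_i\subset X_i\) with \(\alpha(Y_1)\alpha(Y_2)\neq0\).
\end{theorem}

The closest earlier work is that of Rosenberg and Weinberger \cite{RW23} on
compact manifolds with boundary. Their Section~3 gives the existence
statement of Theorem~\ref{thm:main}(1) for the interior of a compact
manifold of dimension at least six that is spin, or has only non-spin
boundary components. Chen \cite{Che26} compares such boundary conditions
with completeness in dimensions at most seven. The necessity in parts (1)
and (2) is known from the partitioned manifold index theorem
\cite{Cec20,Zei22}. Ends of positive scalar curvature over circle bundles
appear in \cite{GL1983,Lot26}, and products with \(\R^2\) are discussed in
\cite[Section~7]{RS94}; we use only the elementary case \(N\times\R^2\) with
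\(\Sc_N\geq0\). To our knowledge, both directions of part (3), the existence
statements for arbitrary topology, and Theorem~\ref{thm:two-factors} are new.
Some hypothesis at infinity is needed in Theorem~\ref{thm:main}, since there
are contractible manifolds with no complete metric of uniformly positive
scalar curvature \cite{CWY17}.

The proof has three ingredients. Section~\ref{sec:bordism} carries complete
metrics across noncompact bordisms, for arbitrary fundamental groups.
Section~\ref{sec:bridges} constructs complete manifolds of positive scalar
curvature with two ends of any prescribed \(\alpha\)-invariant; the main
example has two ends \(K3\times[0,\infty)\). Section~\ref{sec:finite} shows
that nonnegative scalar curvature prevents ends with nonzero
\(\alpha\)-invariant from accumulating in a spin manifold. The last two
sections reduce \(M\), up to bordism, to a locally finite union of standard
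pieces.

All manifolds are smooth. An \emph{open} manifold is connected, noncompact
and without boundary. A \emph{psc metric} is a complete metric with
\(\Sc>0\), and a \emph{upsc metric} is a complete metric with \(\inf\Sc>0\).
Representatives of bordism classes may be disconnected or empty.

\section{Preliminaries}

\begin{definition}
An open manifold \(M\) is \emph{simply connected at infinity} if every
compact set \(K\) lies in a compact set \(K'\) such that all loops in
\(M\setminus K'\) contract in \(M\setminus K\). Any number of ends is
allowed.

The ends of a region \(U\) form a compact open subset \(\cE(U)\) of the space
of ends. Every compact open subset arises in this way, and two regions with
the same ends agree outside a compact set. If \(M\) is oriented, we orient
\(\partial U\) as the boundary of \(M\setminus\Int U\).
\end{definition}

\begin{remark}\label{rem:KO}
The map \(\alpha\) is a ring homomorphism, and it is injective in degrees at
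most seven. The nonzero groups \(KO_m\) with \(0\leq m\leq7\) are generated
by the invariants of a point, \(S^1\), \(\mathbb T^2\) and \(K3\). Here and
below circles carry the nonbounding spin structure. If \(B^8\) is spin and
\(\widehat A(B)=1\), then multiplication by \(\alpha(B)\) is an isomorphism
\(KO_m\to KO_{m+8}\). We fix such a manifold \(B\) with a Ricci-flat metric
\cite{Joy96}. Thus every element of \(KO_m\), \(m\geq0\), is the invariant of
a Ricci-flat manifold \(B^j\times A\) with \(\dim A\leq4\).
\end{remark}

\begin{proposition}\label{prop:reps}
\begin{enumerate}
\item Every class in \(\Omega^{\SO}_m\), \(m\geq1\), has a psc representative.
\item Every class \(c\in\Omega^{\Spin}_m\) has a representative with
\(\Sc\geq0\), and a psc representative if \(\alpha(c)=0\).
\item If \(c\in\Omega^{\Spin}_m\) vanishes in \(\Omega^{\SO}_m\), then
\(c=[N\times S^1]\) for a closed spin manifold \(N\) with \(\Sc\geq0\). If
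also \(\alpha(c)=0\), then \(N\) may be chosen psc.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is proved in \cite{GL1980}. The second claim in (2) follows from
Theorem~\ref{thm:GLS} when \(m\geq5\), and from the injectivity of \(\alpha\)
otherwise. The first claim then follows from Remark~\ref{rem:KO}.

The kernel of \(\Omega_*^{\Spin}\to\Omega_*^{\SO}\) is the ideal generated by
\([S^1]\); see \cite{ABP67} and \cite[Chapter~XI]{Sto68}. So in (3) we have
\(c=[N\times S^1]\), and we may take \(N=N_1\sqcup(B^j\times A)\) with
\(N_1\) psc and \(A\) Ricci-flat of dimension at most four. If
\(\alpha(c)=0\), then \(\alpha(A\times S^1)=0\). Hence \(A\times S^1\)
bounds, and we may replace \(N\) by \(N_1\).
\end{proof}

\begin{proposition}\label{prop:measure}
Let \(M^n\) be oriented, open and simply connected at infinity. For a spin
region \(U\), the element \(\alpha(\partial U)\) depends only on \(\cE(U)\).
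If \(\cS(M)\) is discrete, then \(\cE(U)\cap\cS(M)\) is finite, and there are
\(\alpha_\omega\in KO_{n-1}\), \(\omega\in\cS(M)\), such that
\begin{equation}\label{eq:atoms}
  \alpha(\partial U)=\sum_{\omega\in\cE(U)\cap\cS(M)}\alpha_\omega
  \qquad\text{for every spin region }U.
\end{equation}
\end{proposition}

\begin{proof}
Two spin regions with the same ends contain a common region \(U'\) with
those ends. There the two spin structures differ by a class in
\(H^1(U';\Z/2)\). Loops far enough out in \(U'\) contract in
\(M\setminus\partial U'\), and hence in \(U'\). So the structures agree on a
smaller region \(U''\) with the same ends, and both boundaries are spin
bordant to \(\partial U''\).

We obtain a finitely additive function on the compact open sets of spin
ends. By compactness it vanishes on those that miss \(\cS(M)\). The set
\(\cS(M)\) is closed in the set of spin ends, so if it is discrete, it meets
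\(\cE(U)\) in a finite set. Define \(\alpha_\omega\) to be the value of the
function on a neighborhood of \(\omega\) containing no other point of
\(\cS(M)\). Additivity gives \eqref{eq:atoms}.
\end{proof}

\section{Locally finite surgery and proper bordism}\label{sec:bordism}

Let \(S\) be a framed sphere of codimension at least three in a manifold with
\(\Sc_g>0\), and let \(N\) be a compact tubular neighborhood of \(S\). The
surgery theorem \cite{GL1980,SY1979} gives a metric of positive scalar
curvature on the surgered manifold that equals \(g\) outside \(N\). We use
two features of the Gromov--Lawson construction. First, the new scalar
curvature can be kept above \(\frac12\min_N\Sc_g\); see \cite{BD02}. Second,
the piece replacing \(N\) consists of a compact cap and an outer part. The
outer part has a \(2\)-Lipschitz projection to \(N\) that is the identity
near \(\partial N\), and it ends in a cylinder, of any prescribed length,
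which separates the cap from \(\partial N\).

\begin{lemma}\label{lem:surgery}
Suppose that \(M'\) is obtained from \(M\) by surgery on a locally finite
family of disjoint framed spheres of codimension at least three. If \(M\) has
a psc metric, or a upsc metric, then so does \(M'\).
\end{lemma}

\begin{proof}
Perform the construction in disjoint, locally finite tubular neighborhoods,
with all cylinders of length one. Only completeness needs proof. A divergent
curve of finite length meets only finitely many caps, so it eventually avoids
all of them. The projection from the complement of the caps to \(M\) is
proper and \(2\)-Lipschitz. It takes the tail of the curve to a divergent
curve of finite length in \(M\), which is impossible.
\end{proof}

The next result is a noncompact form of the bordism theorem of Gromov and
Lawson \cite{GL1980}. None of the manifolds in it is assumed compact.

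\begin{theorem}[Proper bordism theorem]\label{thm:bordism}
Let \(W^{n+1}\), \(n\geq5\), be an oriented manifold with
\(\partial W=M\sqcup M_0\). Let \(L\) be the union of \(M\) and the
\(2\)-skeleton of a smooth triangulation of \(W\). Suppose that there is a
proper retraction \(r\colon L\to M\) such that
\[
  TW|_L\oplus r^*TM\quad\text{is spin}.
\]
If \(M_0\) has a psc metric, or a upsc metric, then so does \(M\).
\end{theorem}

\begin{proof}
After we add collars to the boundary, the triangulation gives a locally
finite handle decomposition of \(W\) on \(M\times[0,1]\), with one
\(k\)-handle for each \(k\)-simplex not in \(M=M\times\{0\}\). Handles of
equal index are disjoint and are attached simultaneously. Let \(V\) be the
union of \(M\times[0,1]\) and the handles of index at most two, and write
\(\partial_+V=\partial V\setminus M\). Read downwards, a \(k\)-handle is a
surgery of codimension \(k\); for \(k=n+1\) it adds a sphere. Finitely many
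applications of Lemma~\ref{lem:surgery} therefore give a metric of the
required kind on \(\partial_+V\).

Since \(V\) is a regular neighborhood of \(L\), the map \(r\) extends to a
proper retraction \(V\to M\) with \(TV\oplus r^*TM\) spin. We will attach
three locally finite families of handles to \(V\), of indices one, two and
three, and arrive at \(M\times[0,1]\). On \(\partial_+V\) these are surgeries
of codimension at least \(n-2\geq3\), so Lemma~\ref{lem:surgery} will finish
the proof. In the first two steps, we choose the new attaching spheres
disjoint from the old attaching circles. After shrinking the old attaching
regions, they lie in \(\partial_+V\). All general position adjustments are
taken small enough to preserve local finiteness.

\emph{The \(0\)-handles.} Join each \(0\)-handle \(h\) to \(M\times\{1\}\) by
a new \(1\)-handle, compatibly with the orientations, with foot at \((z,1)\)
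for some \(z\) near \(r(h)\). The feet are locally finite because \(r\) is
proper. The map \(r\) extends over the new handle with image near
\(r(h)\cup r(\{z\}\times[0,1])\), so it remains proper. The spin structure
also extends. The new handles cancel the \(0\)-handles, and we may now assume
that there are none.

\emph{The \(1\)-handles.} Extend the core of each \(1\)-handle vertically to
an arc \(a\) with endpoints in \(M\times\{0\}\). The paths \(r(a)\) are
locally finite. Approximate them by disjoint embedded arcs \(a'\) with the
same endpoints. Attach a new \(2\)-handle along the circle that runs once over
the \(1\)-handle and returns along \(a'\times\{1\}\). The image of this circle
under \(r\) is homotopic, through \(r(a'\times[0,1])\) and the image of the
handle, to \(r(a)\) followed by the reverse of \(a'\). These loops have
locally finite null-homotopies, so \(r\) extends properly. For one of the two
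framings of each circle the spin structure on \(TV\oplus r^*TM\) extends as
well, and we use that framing. The new handles cancel the \(1\)-handles, over
disjoint neighborhoods of the arcs \(a'\). We may now assume that \(V\) has
only \(2\)-handles.

\emph{The \(2\)-handles.} Extend their cores vertically to disks \(D_j\) with
boundary in \(M\times\{0\}\). The singular disks \(r(D_j)\) are locally
finite. Since \(n\geq5\), they are homotopic relative to their boundaries to
disjoint embedded disks \(\Delta_j\subset M\), again locally finite. On the
sphere \(S_j=D_j\cup\Delta_j\) the map \(r\) is null-homotopic, so the spin
condition gives \(\langle w_2(V),[S_j]\rangle=0\). Pushed into
\(\partial_+V\), the sphere \(S_j\) is therefore embedded with trivial normal
bundle. It meets the belt sphere of the \(j\)-th handle in one point and
misses the other handles. The \(3\)-handles attached along these spheres
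cancel all the \(2\)-handles.
\end{proof}

\section{Bridges between spin ends}\label{sec:bridges}

\begin{definition}
Let \(Y\) be a closed spin manifold. A \emph{bridge with section \(Y\)} is a
manifold with a psc metric that is obtained from a compact oriented manifold
with boundary \(Y\sqcup-Y\) by attaching two half-infinite cylinders. The
metric need not be a product on the cylinders, and the spin structure need
not extend over the compact part.
\end{definition}

Two disjoint paraboloids form a bridge with section \(S^1\). To reach \(K3\),
we fill one circle of \(\mathbb T^4\) by a paraboloid and then carry out the
Kummer construction. Filling a circle in this way is familiar from Witten's
bubble of nothing \cite{Wit82}.

Let \(\Gamma\cong(\Z/2)^3\) be the group of diagonal matrices in \(\SO(4)\).
Put \(\iota=-1\) and \(G=\Gamma/\langle\iota\rangle\cong(\Z/2)^2\). Each
element of \(\Gamma\) is holomorphic or antiholomorphic on \(\R^4=\C^2\), so
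\(G\) acts on the minimal resolution \(E\) of \(\C^2/\iota\). The following
lemma adapts the conformal surgery method of Schoen and Yau \cite{SY1979} to
noncompact singular sets.

\begin{lemma}\label{lem:resolve}
Let \(\Gamma\) act isometrically on a \(5\)-manifold \(X\) with a psc metric
\(g\). Suppose that the fixed set of \(\iota\) consists of finitely many
properly embedded lines, each with Fermi coordinates
\((s,x)\in\R\times\R^4\) in which \(\gamma(s,x)=(s,\gamma x)\). Let \(Q\) be
obtained from \(X/\iota\) by replacing \(\R\times\C^2/\iota\) with
\(\R\times E\) near each line. Then \(Q\) has a \(G\)-invariant psc metric.
\end{lemma}

\begin{proof}
We work in disjoint neighborhoods of the lines, so consider one line. All
choices below are invariant. Put \(\rho=|x|\), and fix a compactly supported
smooth function \(b\geq0\) on \(\R\) that is positive on \([0,1]\). Write
\(b_j(s)=b(s-j)\) for \(j\in\Z\).

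We first blow up the metric along the line. Locally uniformly in \(s\),
\[
  \Delta\rho^{-3/2}=-\tfrac34\rho^{-7/2}+O(\rho^{-5/2}),
  \qquad\langle\nabla s,\nabla\rho\rangle=0.
\]
For small \(\rho\) it follows that
\[
  \Delta\bigl(b_j^4\rho^{-3/2}\bigr)
  \leq-\tfrac12b_j^4\rho^{-7/2}+C_jb_j^2\rho^{-3/2}
  \leq\tfrac12C_j^2\rho^{1/2}.
\]
Choose cutoffs \(\chi_j(\rho)\) with small support, equal to one near zero.
Then \(w_j=\chi_jb_j^4\rho^{-3/2}\) vanishes outside a compact subset of
\(X\), and \(\Delta w_j\) is bounded above. For small \(\varepsilon_j>0\), the
function \(w=1+\sum_j\varepsilon_jw_j\) satisfies
\(\frac{16}3\Delta w<\Sc_g\). Off the line, \(\widehat g=w^{4/3}g\geq g\) then
has scalar curvature
\[
  w^{-7/3}\bigl(\Sc_g\,w-\tfrac{16}3\Delta w\bigr)>0.
\]
Near the line \(w=1+\beta(s)\rho^{-3/2}\), with \(\beta\) smooth and positive.
There
\begin{equation}\label{eq:blowup}
  \beta^{-4/3}\widehat g=\bigl(1+\rho^{3/2}/\beta\bigr)^{4/3}\rho^{-2}g.
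\end{equation}

Next we describe a model on \(\R\times E\). Let \(\sigma_1,\sigma_2,\sigma_3\)
be the standard orthonormal coframe of the unit sphere \(S^3\), with
\(\sigma_3\) dual to the Hopf field. Choose smooth concave functions \(a,f\)
on \([0,\infty)\) such that \(a=2t\) near \(0\), \(a=1\) on \([1,\infty)\),
\(f\) is constant on \([0,1]\), and \(f=2-t\) on \([2,\infty)\). Then
\[
  \mathfrak m=e^{2f(t)}d\hat s^2+dt^2+\sigma_1^2+\sigma_2^2+a(t)^2\sigma_3^2
\]
is a smooth metric on \(\R\times E\), where \(t=0\) is the exceptional
sphere, and
\[
  \Sc_{\mathfrak m}=8-2a^2-2a''/a-2f''-2(f')^2\geq4.
\]
Use the coordinate \(y\in\R^4/\iota\) with \(|y|=e^{t-2}\) on \(\{t\geq2\}\).
There \(\mathfrak m=|y|^{-2}(d\hat s^2+|dy|^2)\). Let \(E_2\subset E\) be the
compact part bounded by \(|y|=2\).

To join the two metrics, take \(\lambda=\sum_j\delta_jb_j\) with
\(\delta_j>0\). By choosing the \(\delta_j\) small, we can make \(\lambda\)
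and its first three derivatives smaller than any given positive continuous
function of \(s\). Substitute \(x=\lambda(s)y\) and \(d\hat s=ds/\lambda(s)\),
so that
\[
  \lambda^{-1}dx=dy+\lambda'y\,d\hat s,\qquad
  \frac{d}{d\hat s}=\lambda\frac{d}{ds}.
\]
On the line, \(g=ds^2+|dx|^2\). Hence, for small \(\lambda\), the metric
\eqref{eq:blowup} is uniformly as \(C^2\)-close to \(\mathfrak m\) as we wish
on \(\{1\leq|y|\leq2\}\), in the coordinates \((\hat s,y)\). The first two
\(\hat s\)-derivatives of \(\log\beta\) are also uniformly small. Let
\(\zeta(|y|)\) be a cutoff that vanishes up to and near \(|y|=1\) and equals
one near \(|y|=2\). On \(\R\times E_2\) set
\[
  g_Q=\beta^{4/3}\bigl(\zeta\,\beta^{-4/3}\widehat g+(1-\zeta)\,\mathfrak m\bigr),
\]
and put \(g_Q=\widehat g\) elsewhere. Since \(E_2\) is compact and
\(\mathfrak m\) is invariant under translation in \(\hat s\), the metric
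\(g_Q\) has positive scalar curvature for small \(\lambda\).

Finally, define \(\pi\colon Q\to X/\iota\) by
\(\pi(\hat s,y)=(s,\lambda\zeta y)\) on \(\R\times E_2\) and by the identity
elsewhere. This map is proper. On \(\R\times E_2\) we have
\(\pi^*g\leq C\lambda^2\mathfrak m\) and
\(g_Q\geq\frac12\beta^{4/3}\mathfrak m\), with \(C\) depending only on
\(\zeta\). So \(\pi\) is \(1\)-Lipschitz for small \(\lambda\), and \(g_Q\)
is complete.
\end{proof}

\begin{proposition}\label{prop:bridges}
For \(m\geq1\), every element of \(KO_m\) is the \(\alpha\)-invariant of the
section of a bridge.
\end{proposition}

\begin{proof}
Bridges are preserved by disjoint union, reversal of orientation, and
products with closed Ricci-flat spin manifolds. By Remark~\ref{rem:KO}, it is
enough to realize generators for \(m=1,2,4,8\). The two paraboloids and their
product with \(S^1\) settle the first two cases.

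\emph{The case \(m=4\).} Let \(X_0=\mathbb T^3\times\R^2\) be the product of a
flat cubical torus and a paraboloid, with coordinates \((x_1,x_2,x_3)\) and
\((x_4,x_5)\). Let \(\Gamma\) act on \(x_1,\ldots,x_4\). The fixed set of
\(\iota\) consists of the eight lines \(\{p\}\times\{0\}\times\R\) with
\(2p=0\), and all of \(\Gamma\) fixes these lines. Remove small balls around
the eight points \((p,0,0)\), and let \(X\) be the double of what remains. By
the equivariant connected sum construction (see \cite{Han08}), \(X\) has a
\(\Gamma\)-invariant psc metric.

Outside a compact set, \(X\) consists of two copies of
\(\mathbb T^4\times[1,\infty)\). The fourth coordinate on \(\mathbb T^4\) is
the angle \(\phi\) from the \(x_5\)-axis, and \(\Gamma\) acts by changing the
signs of \(x_1,x_2,x_3,\phi\). The fixed set of \(\iota\) in \(X\) consists of
sixteen lines. Each is the double of a half-line, so it runs from one end to
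the other and passes through the same point of \(\mathbb T^4\) in both. Its
normal bundle is the orthogonal sum of four line bundles with distinct
\(\Gamma\)-characters. On both halves, orient them by
\(\partial_{x_1},\partial_{x_2},\partial_{x_3},\partial_\phi\). These
orientations match under the doubling, and they determine Fermi coordinates
as in Lemma~\ref{lem:resolve}.

The lemma gives an oriented manifold \(Q^5\) with a \(G\)-invariant psc
metric. In each end, all sixteen lines are resolved using the standard
complex structure of \(\mathbb T^4\). By the uniqueness of equivariant tubular
neighborhoods, each end of \(Q\) is therefore equivariantly diffeomorphic to
\(\Km\times[1,\infty)\), where \(\Km\) is the Kummer \(K3\) surface. Thus
\(Q\) is a bridge with section \(\Km\).

\emph{The case \(m=8\).} Hitchin \cite{Hit74b} constructed a free action of
\(G\cong(\Z/2)^2\) on a \(K3\) surface \(H\), by holomorphic and
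antiholomorphic maps. By Yau's theorem it preserves a Ricci-flat metric. The
diagonal action on \(Q\times H\) is free, isometric and
orientation-preserving. Its quotient is a bridge with section
\[
  Y=(\Km\times H)/G,\qquad\widehat A(Y)=\tfrac14\cdot2\cdot2=1,
\]
provided that \(Y\) is spin.

To check this, let \(1\neq\gamma\in G\). Its lifts to the spin structure of
\(\Km\) have order four, because its fixed set has a two-dimensional
component. Its lifts to the spin structure of \(H\) also have order four.
Otherwise \(H/\gamma\) would be spin with signature \(\pm8\), contrary to
Rokhlin's theorem. In both cases the lifts of \(G\) thus form the quaternion
group, and the two extensions of \(G\) are isomorphic. This group acts
diagonally on the spin structure of \(\Km\times H\), with its center acting
trivially. So the action of \(G\) lifts, and \(Y\) is spin.
\end{proof}

\section{A finiteness theorem for spin ends}\label{sec:finite}

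Let \(X^n\) be a complete spin manifold, \(\mathfrak S\) its real
Clifford-linear spinor bundle, and \(D\) the Dirac operator. The bundle
\(\mathfrak S\mathbin{\widehat\otimes}\mathrm{Cl}_{0,1}\), which is a sum of
two copies of \(\mathfrak S\), has a parallel symmetric involution
\(\epsilon\) anticommuting with \(D\). We use the partitioned manifold index
theorem in the following form.

\begin{theorem}[{\cite[Section~2 and Appendix~A]{Zei22}}]\label{thm:callias}
If \(h\colon X\to\R\) is smooth and proper with bounded gradient, then
\(D+h\epsilon\) is Fredholm. Its index in \(KO_{n-1}\) equals
\(\alpha(h^{-1}(t))\) for every regular value \(t\).
\end{theorem}

The first assertion of the next theorem is the new obstruction. The second is
known, and comes out of the same proof. The function space we use is Carron's
space for operators that are non-parabolic at infinity \cite{Car01}.

\begin{theorem}\label{thm:finite}
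Let \(X\) be a connected complete spin manifold with \(\Sc\geq0\) outside a
compact set. Then the number of pairwise disjoint regions \(U\subset X\) with
\(\alpha(\partial U)\neq0\) is bounded. There is no such region if \(\Sc>0\)
everywhere, or if \(\Sc\) has a positive lower bound outside a compact set.
\end{theorem}

\begin{proof}
Choose a compact set \(K\) with nonempty interior outside which \(\Sc\geq0\).
Let \(\cV\) be the completion of the compactly supported smooth spinors in the
norm
\[
  \lVert u\rVert_{\cV}^2=\int_X|Du|^2+\int_K|u|^2.
\]
By the Lichnerowicz formula this norm controls \(\lVert\nabla u\rVert_{L^2}\).
By the Kato and Poincar\'e inequalities it then controls the \(H^1\)-norm on
every compact set. So \(\cV\) embeds in \(H^1_{\mathrm{loc}}\), does not depend
on \(K\), and is preserved by smooth functions with compactly supported
gradient. By Rellich's theorem, \(D\colon\cV\to L^2\) has closed range and a
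finite-dimensional kernel \(\cH\). Put
\[
  \cW=\{u\in\cV: Du\text{ has compact support}\}.
\]

We claim that
\begin{equation}\label{eq:dimension}
  \dim\cW/(\cW\cap L^2)\leq2\dim\cH.
\end{equation}
Suppose that \(u\in\cW\) and that \(\int\langle Du,\varphi\rangle=0\) for all
\(\varphi\in\cH\). This imposes at most \(\dim\cH\) linear conditions on
\(u\). The functional \(\varphi\mapsto\int\langle Du,\varphi\rangle\) is
bounded on \(\cV\) and vanishes on \(\cH\). As \(D\) has closed range, it
equals \(\varphi\mapsto\int\langle v,D\varphi\rangle\) for some \(v\in L^2\).
Thus \(Dv=Du\). Since \(X\) is complete, \(v\) is a limit of compactly
supported smooth spinors in the graph norm. Hence \(v\in\cW\cap L^2\) and
\(u-v\in\cH\), which proves \eqref{eq:dimension}.

Call a region \(U\) \emph{quiet} if every element of \(\cW\) is square
integrable on \(U\). If \(U\) is not quiet, multiplication by a cutoff gives
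an element of \(\cW\setminus L^2\) supported in \(U\). By
\eqref{eq:dimension}, a disjoint family contains at most \(2\dim\cH\) regions
that are not quiet. If \(\Sc>0\) everywhere, the Lichnerowicz formula gives
\(\cH=0\). If \(\Sc\) has a positive lower bound at infinity, it gives
\(\cV\subset L^2\). In both cases all regions are quiet. It remains to show
that \(\alpha(\partial U)=0\) whenever \(U\) is quiet.

We may assume that \(U\) is connected and noncompact, with nonempty boundary.
Let \(X'\) be its double, with a complete metric equal to the given one on
both halves outside a compact set. An element of \(\cW(X')\), cut off to one
half, transplants to an element of \(\cW(X)\) supported in \(U\). Therefore
\(\cW(X')\subset L^2\). From now on we work on \(X'\), with sections of
\(\mathfrak S\mathbin{\widehat\otimes}\mathrm{Cl}_{0,1}\). Choose a proper
smooth function \(x\colon X'\to\R\) with \(|dx|\leq1\) and regular zero set
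\(\partial U\). Choose also a nonzero smooth function \(h_0\geq0\) supported
in \(\{|x|<1\}\).

The operator \(D_0=D+h_0\epsilon\colon\cV\to L^2\) is a compact perturbation
of \(D\), so it has closed range. If \(D_0u=0\), then \(u\in\cW\subset L^2\).
We may therefore integrate by parts, and since \(\epsilon\) anticommutes with
\(D\),
\[
  0=\int\langle D_0u,\epsilon u\rangle=\int h_0|u|^2.
\]
Thus \(u\) is harmonic and vanishes on an open set, and \(u=0\) by unique
continuation. Consequently \(\lVert D_0u\rVert_{L^2}\geq c\lVert u\rVert_{\cV}\)
for some \(c>0\).

Given \(\delta>0\), choose a smooth odd function \(\kappa\) with
\(0\leq\kappa'\leq\delta\) that vanishes on \([0,1]\) and is affine on
\([2,\infty)\), with slope in \((0,\kappa(2)^2]\). Put \(k=\kappa(x)\) and
\(h=h_0+k\). Then \(h_0k=0\), and \(k^2\geq|dk|\) where \(|x|\geq2\). For
compactly supported smooth \(u\) we get
\begin{align*}
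  \lVert(D+h\epsilon)u\rVert_{L^2}^2
  &\geq\lVert D_0u\rVert_{L^2}^2+\int\bigl(k^2-|dk|\bigr)|u|^2\\
  &\geq c^2\lVert u\rVert_{\cV}^2-\delta\int_{|x|\leq2}|u|^2
  \geq\frac{c^2}2\lVert u\rVert_{\cV}^2
\end{align*}
once \(\delta\) is small. Such spinors form a core, so \(D+h\epsilon\) has
trivial kernel and index zero. A high regular level of \(h\) is a level of
\(x\), and is spin bordant to \(\pm\partial U\). Theorem~\ref{thm:callias} now
gives \(\alpha(\partial U)=0\).
\end{proof}

\section{Bordism over a tree}\label{sec:tree}

Let \(M^n\) be an oriented, simply connected open manifold. Exhaust it by
compact connected regions \(K_j\subset\Int K_{j+1}\) whose complements have no
relatively compact components. The components of the hypersurfaces
\(\partial K_j\) cut \(M\) into compact connected \emph{blocks}. Each such
component separates \(M\), so the dual graph is a locally finite tree \(T\).
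Take \(K_0\) as its root \(o\), and direct the edges away from \(o\). Every
vertex has an outgoing edge. We write \(P_v\) for the block at a vertex \(v\),
\(Y_e\) for the hypersurface at an edge \(e\), and \(U_e\) for the region
beyond \(Y_e\).

Suppose that some vertices are labeled \emph{spin}, and that all successors
of a spin vertex are spin. Give each edge the label of its terminal vertex.
Call the root \emph{exceptional} if it is not spin but all its outgoing edges
are. We assume that every vertex, other than an exceptional root, has an
outgoing edge with its own label, and we choose one such edge as the
\emph{preferred} edge. At an exceptional root we prefer any one outgoing edge.
Let \(\rho_v\) be the ray of preferred edges starting at \(v\).

\begin{definition}
A \emph{\(T\)-manifold} is an oriented \(n\)-manifold cut along closed
hypersurfaces \(Y_e\) into compact blocks \(P_v\) in the pattern of \(T\),
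together with a spin structure on the union of the blocks at spin vertices.
The pieces may be disconnected or empty. Its \emph{cycle} is the family of
classes \(c_e=[Y_e]\), taken in \(\Omega_{n-1}^{\Spin}\) if \(e\) is spin and
in \(\Omega_{n-1}^{\SO}\) otherwise. A \emph{\(T\)-bordism} is an oriented
bordism with the same kind of decomposition and spin structure, extending
those on its boundary.
\end{definition}

A \(T\)-manifold or \(T\)-bordism has a proper map to \(T\) that takes the
block at \(v\) into the \(\frac12\)-neighborhood of \(v\). We write
\(\tau\colon M\to T\) for this map. A cycle is \emph{balanced}: at each vertex
\(v\), the incoming class equals the sum of the outgoing classes in the
bordism group given by the label of \(v\). At the root the incoming class is
zero.

Given two outward rays \(\rho_-,\rho_+\) from a vertex \(v\), we can lay a
cylinder \(Y\times\R\) along them, with one segment at each vertex. If a spin
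edge occurs, \(Y\) must be spin. The result is a \(T\)-manifold with cycle
\([Y](\rho_+-\rho_-)\). If \(v\) is not spin, we can do the same with a bridge
with section \(Y\), putting its compact part at \(v\).

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item Two \(T\)-manifolds with the same cycle are \(T\)-bordant. If the root
is exceptional, this holds after adding a closed psc manifold to the second
one.
\item Let \((c_e)\) be a balanced family. If the root is exceptional, assume
that it is balanced there in spin bordism. Choose any representative \(Y'_e\)
of \(c_e\) for each non-preferred edge \(e\). Then \((c_e)\) is the cycle of a
\(T\)-manifold \(\bigsqcup_eY'_e\times\R\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose bordisms \(Z_e\) between corresponding hypersurfaces, spin
when \(e\) is spin. At each vertex \(v\), the two blocks and the adjacent
\(Z_e\) form a closed \(n\)-manifold \(C_v\), which is spin when \(v\) is.
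Working outwards from the root, add a disjoint copy of \(\pm C_v\) to \(Z_e\)
for the preferred edge \(e\) at \(v\), so that the new \(C_v\) bounds. This
affects only the next vertex. At an exceptional root, cancel the oriented
class of \(C_o\) by adding a closed psc manifold to the second block instead,
using Proposition~\ref{prop:reps}(1). Null-bordisms of the \(C_v\), glued along
the \(Z_e\), form a \(T\)-bordism.

For (2), let \(e\) be a non-preferred edge from \(v\) to \(v'\). Lay
\(Y'_e\times\R\) along \(\rho_-=\rho_v\) and \(\rho_+=e\cup\rho_{v'}\). This is
allowed, because if \(e\) is not spin, then no edge of these rays is spin.
Each vertex lies on only finitely many of the rays, so the union is a
\(T\)-manifold. Its cycle equals \(c_e\) on every non-preferred edge. By the
balance equations and induction from the root, it equals \(c_e\) on the
preferred edges too.
\end{proof}

\begin{lemma}\label{lem:retract}
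Let \(\tau\colon M\to Z\) be one of the following maps:
\begin{enumerate}
\item the map \(M\to T\) of a simply connected open manifold that is simply
connected at infinity;
\item the product \(X_1\times X_2\to T_1\times T_2\) of the maps of two simply
connected open manifolds.
\end{enumerate}
Let \(M\) be a boundary component of \(W\), and let \(f\colon W\to Z\) be a
proper extension of \(\tau\). Then, for some triangulation of \(W\), there is a
proper retraction \(r\colon L\to M\) such that the sets
\(f(\sigma)\cup\tau r(\partial\sigma)\) have uniformly bounded diameter as
\(\sigma\) ranges over the \(2\)-simplices.
\end{lemma}

\begin{proof}
Triangulate \(W\) so that the image of each simplex has diameter at most one.
Send each vertex \(p\notin M\) to a point of \(M\) whose image is within a
fixed distance of \(f(p)\). Since the blocks are connected, \(r\) extends over
the edges by paths whose images in \(Z\) have bounded diameter. The loops
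\(r(\partial\sigma)\) then tend to infinity, and all of them contract in \(M\).

It suffices to show that, for each compact \(K\), all but finitely many of
these loops contract in \(M\setminus K\). Indeed, we can then choose a locally
finite family of null-homotopies, using an exhaustion. In case (1) this
property is the hypothesis. In case (2) we may take \(K=K'\times K''\). By the
diameter bound, all but finitely many of the loops \((\gamma_1,\gamma_2)\) have
\(\gamma_1\) disjoint from \(K'\) or \(\gamma_2\) disjoint from \(K''\). In the
first case, deform \(\gamma_2\) in \(X_2\) to a point outside \(K''\), and then
contract \(\gamma_1\). This homotopy avoids \(K\). The second case is
symmetric.
\end{proof}

\section{The classification theorem}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with necessity. In (2) it follows from Theorem~\ref{thm:finite}
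applied to \(M\). In (1) it follows from the same theorem applied to the
double of a connected spin region. For (3), suppose that
\(\omega\in\cS(M)\) is not isolated. A connected spin region containing the
end \(\omega\) then has infinitely many ends in \(\cS(M)\). So it contains
arbitrarily many disjoint regions \(U\) with \(\alpha(\partial U)\neq0\).
Applying Theorem~\ref{thm:finite} to its double, we see that \(M\) has no
complete metric with \(\Sc\geq0\) outside a compact set.

For sufficiency, assume that \(\cS=\cS(M)\) is discrete, and that it is empty
if \(M\) is spin. We will construct a psc metric, which is upsc when \(\cS\)
is empty.

\emph{The tree.} Cut \(M\) as in Section~\ref{sec:tree}. Discard each
hypersurface \(Y_e\) for which \(U_e\) is not spin but all its ends are. By
K\"onig's lemma only finitely many hypersurfaces are discarded beyond such an
edge, so the merged blocks are still compact. In the resulting tree \(T\),
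label the terminal vertex of \(e\) spin if \(U_e\) is spin, and label the root
spin if \(M\) is spin. Every non-spin edge now leads to a non-spin end, so
preferred edges exist. Choosing spin structures on the maximal spin branches
makes \(M\) a \(T\)-manifold. Let \(c\) be its cycle.

\emph{The model.} For each \(\omega\in\cS\), let \(v\) be the last non-spin
vertex on the ray from the root to \(\omega\). By
Proposition~\ref{prop:bridges}, there is a bridge whose section has invariant
\(\alpha_\omega\). Lay it along \(\rho_-=\rho_v\) and the ray \(\rho_+\) from
\(v\) to \(\omega\). By Proposition~\ref{prop:measure} each \(v\) occurs only
finitely often, so these bridges form a \(T\)-manifold. Subtract its cycle
from \(c\) and call the result \(c'\). If the root is not exceptional, the
rays \(\rho_-\) contain no spin edges, and \eqref{eq:atoms} gives
\begin{equation}\label{eq:vanish}
  \alpha(c'_e)=0\qquad\text{for every spin edge }e.
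\end{equation}

If the root is exceptional, \eqref{eq:vanish} holds off the ray \(\rho_o\).
The sum of the outgoing classes of \(c'\) at the root vanishes in oriented
bordism. By Proposition~\ref{prop:reps}(3) it equals \([N\times S^1]\), where
\(\Sc_N\geq0\), and where \(N\) is psc if \(\cS\) is empty. Give
\(N\times\R^2\) the product metric with a paraboloid. Put \(N\times D^2\) at the
root, lay the end along \(\rho_o\), and subtract this cycle from \(c'\) as
well. Now \(c'\) is balanced in spin bordism at every vertex. By induction
along \(\rho_o\), it satisfies \eqref{eq:vanish} on all edges.

In either case, Proposition~\ref{prop:reps} gives a psc representative of
every \(c'_e\). By Lemma~\ref{lem:tree}(2), \(c'\) is the cycle of a union of
psc cylinders. Lemma~\ref{lem:tree}(1) then gives a \(T\)-bordism \(W\) from
\(M\) to a manifold \(M_0\) made up of these cylinders, the bridges, and
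possibly \(N\times\R^2\) and a closed psc manifold. Thus \(M_0\) has a psc
metric. If \(\cS\) is empty, there are no bridges, and every component can be
scaled to have \(\Sc\geq1\).

\emph{The spin condition.} Take \(r\colon L\to M\) from
Lemma~\ref{lem:retract} and put \(\xi=TW|_L\oplus r^*TM\). Over \(M\), the
bundle \(\xi=\R\oplus TM\oplus TM\) has a canonical spin structure. Wherever
\(TM\) has a spin structure, the canonical one is the sum of that structure
with itself. Call a simplex \(\sigma\) \emph{good} if \(\sigma\) and
\(r(\sigma)\) lie in the union of the spin blocks of \(W\). On the good
simplices, \(\xi\) is a sum of spin bundles, compatibly with the structure over
\(M\). Extend the spin structure over the remaining vertices and edges. On each
remaining \(2\)-simplex there is an obstruction in \(\Z/2\). Adding a map
\(S^2\to M\) to \(r|_\sigma\) changes this obstruction by the value of
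\(w_2(M)\) on the sphere.

If \(M\) is spin, all simplices are good. Otherwise, spheres with
\(w_2\neq0\) exist by the Hurewicz theorem, and we must add them while keeping
\(r\) proper. It suffices to prove the following: for each compact \(K\) and all
but finitely many \(2\)-simplices \(\sigma\) that are not good, the component
of \(M\setminus K\) containing \(r(\partial\sigma)\) contains such a sphere.

Beyond a spin edge \(e\), all but finitely many \(2\)-simplices are good,
because \(r(\sigma)\) is connected and, with finitely many exceptions, meets
\(U_e\) and misses \(Y_e\). Choose \(K'\) for \(K\) as in the definition of
simple connectivity at infinity. Choose a depth in \(T\) at which all the
regions \(U_e\) miss \(K'\). There are finitely many edges at this depth. So
all but finitely many of the \(2\)-simplices that are not good have
\(r(\partial\sigma)\subset U_e\) for a non-spin edge \(e\) at this depth. The
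region \(U_e\) is connected and not spin, so it receives a map from a closed
connected surface \(F\) on which \(w_2(M)\) is nonzero. All loops of \(F\)
contract in \(M\setminus K\). Hence the map is homotopic in \(M\setminus K\) to
one that factors through the collapse \(F\to S^2\). This is the required
sphere.

After these modifications \(r\) is proper and \(\xi\) is spin.
Theorem~\ref{thm:bordism} completes the proof.
\end{proof}

\begin{example}\label{ex:K3}
Let \(P\) be the nontrivial \(S^3\)-bundle over \(S^2\), which is not spin. For
\(1\leq k<\infty\), the connected sum \(M_k\) of \(k\) copies of \(K3\times\R\)
has no psc metric. The manifold \(M_k\#P\) has a psc metric, but no upsc
metric. Now let \(M_\infty\) be the connected sum of infinitely many copies,
arranged along a ray. The \(K3\) ends of \(M_\infty\#P\) accumulate at a spin
end, so this manifold has no complete metric with \(\Sc\geq0\). If we add
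infinitely many copies of \(P\) along the ray, the limiting end is no longer
spin, and a psc metric exists again.
\end{example}

\begin{remark}
Theorem~\ref{thm:main} also decides when \(M\) has a complete metric with
\(\Sc\geq0\). If \(M\) has no psc metric, then it has at least two ends, and
any such metric is Ricci-flat by Kazdan's theorem \cite{Kaz82}. By the
Cheeger--Gromoll splitting theorem, the only additional manifolds are
therefore the cylinders \(N\times\R\) with \(N\) closed and Ricci-flat.
\end{remark}

\subsection{The two-factor case}

A product of two simply connected open manifolds need not be simply connected
at infinity, as \(\R^2\) shows. We therefore work over a product of trees.

\begin{proof}[Proof of Theorem~\ref{thm:two-factors}]
Put \(M^n=X_1\times X_2\), and let \(T_i\) be the tree of \(X_i\). If both
factors are spin, label all vertices spin and use spin bordism. Otherwise
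label none and use oriented bordism. By Lemma~\ref{lem:tree}, there are
\(T_i\)-bordisms \(W_i\) from \(X_i\) to \(X_i'=\bigsqcup_eY_{i,e}\times\R\),
where the \(Y_{i,e}\) are closed connected hypersurfaces of \(X_i\). Then
\((W_1\times X_2)\cup(X_1'\times W_2)\) is a bordism from \(M\) to
\[
  \bigsqcup_{e,e'}Y_{1,e}\times Y_{2,e'}\times\R^2.
\]
It has a proper map to \(T_1\times T_2\), which we choose to factor through
\(\R^2\) on each of these components.

By Proposition~\ref{prop:reps}, \(Y_{1,e}\times Y_{2,e'}\) is bordant to a
closed manifold \(N_{e,e'}\) with \(\Sc\geq0\). We may take \(N_{e,e'}\) psc in
the oriented case, and also when \(\alpha(Y_{1,e})\alpha(Y_{2,e'})=0\). Attach
the products of these bordisms with \(\R^2\). We obtain a bordism \(W\), proper
over \(T_1\times T_2\), from \(M\) to
\(M_0=\bigsqcup N_{e,e'}\times\R^2\). With paraboloid metrics on the planes,
\(M_0\) is psc. It is upsc after scaling if every \(N_{e,e'}\) is psc.

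Take \(r\) from Lemma~\ref{lem:retract}. In the spin case,
\(TW|_L\oplus r^*TM\) is spin. Otherwise one factor, say \(X_1\), receives a map
from \(S^2\) on which \(w_2\) is nonzero. The complement in \(M\) of any product
of compact sets is connected and contains a copy of this sphere. So, as in the
previous proof, we can modify \(r\) on the \(2\)-simplices to make the bundle
spin, keeping \(r\) proper. Theorem~\ref{thm:bordism} gives both existence
statements.

Finally, suppose that both factors are spin and that
\(\alpha(Y_1)\alpha(Y_2)\neq0\). We use the standard codimension-two argument.
Each \(Y_i\) separates \(X_i\), so it is the regular zero set of a proper
function \(x_i\colon X_i\to\R\). The regular fibers of the proper map
\(x=(x_1,x_2)\) are spin bordant to \(Y_1\times Y_2\). Choose \(t>0\) so that
\(U=\{|x|\geq t\}\) is a region, and pull back the flat Mishchenko bundle of
\(\Z\) by \(x/|x|\colon U\to S^1\). The twisted index of \(\partial U\) lies in
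\[
  KO_{n-1}(C^*\Z)\cong KO_{n-1}\oplus KO_{n-2},
\]
and its second component is \(\pm\alpha(Y_1)\alpha(Y_2)\neq0\). Given a complete
metric on \(M\), extend its restriction to \(U\) to a complete metric on
\(U\cup(\partial U\times(-\infty,0])\). By \cite[Theorem~2.1]{Zei22}, when such
a twisted index is nonzero, a bound \(\Sc\geq\sigma>0\) can hold only over
intervals of bounded length in the signed distance from \(\partial U\). Hence
\(\inf_U\Sc\leq0\), and \(M\) has no upsc metric.
\end{proof}

\end{document}
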